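\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}

\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\P{\mathbb P}\def\bT{\mathbb T}
\def\fM{\mathfrak M}\def\fm{\mathfrak m}
\def\cM{\mathcal M}\def\cT{\mathcal T}\def\cN{\mathcal N}\def\cL{\mathcal L}
\def\cO{\mathcal O}\def\cC{\mathcal C}\def\cZ{\mathcal Z}\def\cD{\mathcal D}\def\cR{\mathcal R}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\Ga{\Gamma}\def\si{\sigma}
\def\vt{\vartheta}\def\ve{\varepsilon}\def\Om{\Omega}
\def\ev{\textnormal{ev}}\def\tev{\widetilde{\textnormal{ev}}}
\def\nd{\textnormal{d}}\def\ee{\textnormal{e}}
\def\Res{\operatorname*{Res}}\def\Def{\textnormal{Def}}
\def\aut{\mathfrak{aut}}\def\aff{\mathfrak{aff}}
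\def\lra{\longrightarrow}\def\ov#1{\overline{#1}}

\begin{document}

\title{Lower Bounds for Counts of Real Elliptic Space Curves\\ through Real Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We determine the signed count of real genus~1 degree~$d$ curves through $2d$ real points in~$\P^3$ for every~$d$. It is nonzero for all even $d\ge4$ and grows like $(2d)!$ up to an exponential factor. In even degrees, real elliptic curves through any generic real points are therefore as numerous as complex ones on the logarithmic scale. The main tool is a torus localization formula that allows real point constraints, even though the torus has no real fixed points.
\end{abstract}

\tableofcontents

\section{Introduction}

The number of real curves through a collection of points depends on the position of the points. A signed count that does not depend on it gives a lower bound for all generic positions at once. For rational curves, such counts are due to Welschinger \cite{Wel4,Wel6}. When all the points are real, they are logarithmically equivalent to the complex counts in~$\P^2$ \cite{IKS2} and, for odd degrees, in~$\P^3$ \cite{BM}.

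Much less is known in positive genus. Welschinger's signs do not give an invariant in the plane \cite[Section~3]{IKS1}, and the positive-genus invariants of del Pezzo surfaces in~\cite{Sh} require a disconnected real locus. For threefolds, Niu and Zinger~\cite{NZ} extract lower bounds from the real Gromov-Witten invariants of Georgieva and Zinger~\cite{GZ1} and evaluate them for~$\P^3$ up to degree~8. These bounds concern conjugate pairs of points. In genus~1, there is also an invariant count with real points \cite[Theorem~1.5]{GZ1}. However, the computations of \cite{GZ3,NZ} place the constraints at torus fixed points, and $\R\P^3$ contains none. To our knowledge, the genus~1 counts with real points have not been determined in any even degree above~4. In this paper we determine them in all degrees and prove the genus~1 analogue of the logarithmic equivalence theorem.

For $g=0,1$ and $d\in\Z^+$, let $\fM_g(d)$ be the moduli space of real degree~$d$ maps $f\colon C\lra\P^3$ from smooth genus~$g$ curves with $C(\R)\neq\emptyset$. It is an orbifold of dimension~$4d$, which we orient in Section~\ref{orient_subs}. An \textsf{admissible orientation} of $C(\R)$ is any orientation if $g=0$, and the orientation given by a nonzero real holomorphic differential if $g=1$. There are two of them, and they are opposite. Denote by $\oint$ the pullback by~$f$ followed by integration over~$C(\R)$. Let $\nu$ be the $SO(4)$-invariant volume form of volume~1 on $L=\R\P^3$ and define
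\begin{equation}\label{Wdfn_e}
W_{g,d}=\int_{\fM_g(d)}\Big(\oint\nu\Big)^{2d}.
\end{equation}
By Corollary~\ref{inv_crl}, $W_{g,d}$ is a signed count of the smooth real genus~$g$ degree~$d$ curves through any $2d$ generic points of~$\R\P^3$. This is a self-contained version, for~$\P^3$, of the invariance theorems of \cite{Wel6,GZ1}. The orientations involve one overall sign for each genus.

Let $x(s)=s+\ldots$ and $r(s)$ be the power series defined by
\begin{equation}\label{xdfn_e}
s=\sum_{d\text{ odd}}\big((d-2)!!\big)^4\frac{x^{2d-1}}{(2d-1)!}\,,\qquad
r(s)=\frac{s}{16}\int_0^s x(t)^2\,\nd t\,,
\end{equation}
where $(-1)!!=1$.

\begin{thm}\label{main_thm}
With the overall signs chosen so that $W_{0,1},W_{1,4}>0$,
\begin{align}
\label{g0_e}
\sum_{d=1}^{\infty}W_{0,d}\frac{s^{2d-1}}{(2d-1)!}&=x(s),\\
\label{g1_e}
\sum_{d=1}^{\infty}W_{1,d}\frac{s^{2d-1}}{(2d-1)!}&=\frac{r'(s)}{4}-\frac{r(s)}{2}\bigg(\frac1s+\frac{x'(s)}{x(s)}\bigg).
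\end{align}
\end{thm}

Let $E_{1,d}$ be the number of complex genus~1 degree~$d$ curves through $2d$ generic points in~$\P^3$. Let $R_{1,d}$ be the minimum, over generic collections of $2d$ real points, of the number of these curves that are real. Thus, $|W_{1,d}|\le R_{1,d}\le E_{1,d}$.

\begin{thm}\label{growth_thm}
The number $W_{1,d}$ vanishes if $d$ is odd or $d=2$. For even $d\ge4$,
\begin{equation}\label{bound_e}
R_{1,d}\ge(-1)^{d/2}W_{1,d}\ge\frac45\cdot\frac{(2d-2)!}{48^{d/2}}>0.
\end{equation}
Furthermore, there exist $c,\si_0\in\R^+$ such that, as $d\lra\infty$ through even values,
\begin{gather}
\label{asymp_e}
|W_{1,d}|\sim c\,(2d)!\,\si_0^{-2d}\,d^{-3/2},\\
\label{logeq_e}
\log R_{1,d}=2d\log d+O(d),\qquad \log E_{1,d}=2d\log d+O(d).
\end{gather}
\end{thm}

For example, at least 252 of the 2860 elliptic sextics through 12 generic real points are real. Table~\ref{num_tab} compares the new bounds with those of~\cite{NZ}. The values $W_{1,2}=0$ and $|W_{1,4}|=1$ agree with classical geometry; neither is used in the proof. The genus~0 numbers were already computable by the methods of \cite{BM,BG,CZ}. We need them in the form~\eqref{g0_e}, which we derive along the way; it gives the known values $1,-1,45,-14589,17756793$ for $d=1,3,5,7,9$.

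\begin{table}[ht]
\renewcommand{\arraystretch}{1.4}
\centering
\begin{tabular}{|l|c|c|c|c|c|}
\hline $d$&2&4&6&8&10\\
\hline $E_{1,d}$, from \cite[Table~1]{NZ}&0&1&2860&23276160&\\
\hline bound for $d$ conjugate pairs, from \cite[Table~2]{NZ}&0&1&4&1000&\\
\hline $W_{1,d}$&0&1&$-252$&244008&$-662226624$\\
\hline
\end{tabular}
\caption{Counts of genus~1 degree~$d$ curves through $2d$ points in $\P^3$}
\label{num_tab}
\end{table}

The form $\oint\nu$ has a closed equivariant extension, but the localization theorem does not apply to~\eqref{Wdfn_e}. The reason is that this form jumps whenever a real rational tail splits off. We cancel the jumps by replacing $\nu$ with an equivariant bounding cochain. Bounding cochains are due to~\cite{FOOO}, and their use as point constraints to~\cite{ST}. Netser Zernik~\cite{Ze} obtains a genus~0 localization formula with boundary constraints for~$\R\P^{2m}$, which does contain a fixed point. Our argument instead exploits the absence of fixed points in~$L$. This makes the constant~1 equivariantly exact, and lets us deform the bounding cochain to a form that does not see the tails at all. The real point constraints then enter the usual localization formula through a single scalar; see Proposition~\ref{loc_prp}. Our treatment of the resulting sums over fixed loci uses ideas of \cite{Gi,PSW,Wal,PZ}.

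We make no claim for $g\ge2$. In these genera a loop of real curves can reverse one real circle and preserve another, so admissible orientations have no analogue.

In Section~\ref{overview_sec}, we deduce Theorem~\ref{main_thm} from Propositions~\ref{loc_prp} and~\ref{sum_prp}. Section~\ref{strata_sec} describes the orientations and the boundary strata of the moduli spaces. The two propositions are proved in Sections~\ref{loc_sec} and~\ref{sum_sec}, and Theorem~\ref{growth_thm} in Section~\ref{appl_sec}.

\section{Overview of the proof}\label{overview_sec}

The torus $\bT=(\R/\Z)^2$ acts on $\R^4=\C^2$ with weights $\al_1,\al_2$, and thus on $\P^3$ and~$L$. We use the equivariant differential $\nd_\al=\nd-\iota_\xi$, where $\xi$ is the vector field generated by $\al=(\al_1,\al_2)$. Let $H$ be the equivariant Fubini-Study form; it restricts to zero on~$L$. The fixed points of $\P^3$ are $P_h$ with $h\in\{\pm\al_1,\pm\al_2\}$, where $H|_{P_h}=h$ and $P_{-h}$ is conjugate to~$P_h$. Set
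$$\be=\al_1\al_2,\qquad |\al|^2=\al_1^2+\al_2^2,\qquad R(h)=h^4-|\al|^2h^2+\be^2,\qquad \vt=q\frac{\partial}{\partial q}\,,$$
$$\Om_g=\sum_{d=1}^{\infty}W_{g,d}\,q^d\frac{s^{2d}}{(2d)!}\,.$$
We assign the degrees $2,4,-2$ to $\al_i,q,s$, respectively.

Let $\cM_0(d)$ be the space of elements of $\fM_0(d)$ with a non-real point $p^+\in C$. We orient $C(\R)$ as the boundary of the half containing~$p^+$ and denote by $\kappa_0$ the pullback of~$H$ by the evaluation at~$p^+$. Let $\cM_1(d)$ be the space of elements of $\fM_1(d)$ with an admissible orientation and set $\kappa_1=1/2$.

Suppose $\cZ$ is a component of the $\bT$-fixed locus in the stable map compactification of~$\cM_g(d)$. The nodes and the contracted components of a fixed map are sent to the points~$P_h$, and so none of them is real. Thus, the compactification is an oriented orbifold near~$\cZ$; see Section~\ref{orient_subs}. Each real circle of the domain is the equator of a component that covers a line $P_hP_{-h}$ with some degree~$d'$. We choose the sign of~$h$ so that the oriented circle bounds the hemisphere containing the preimage of~$P_h$. Let $\mu(\cZ)$ be the sum of $d'/h$ over the real circles and define
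\begin{equation}\label{Gdfn_e}
G_g(w)=\sum_{d=1}^{\infty}q^d\sum_{\cZ}\big(\ee^{w\mu(\cZ)}-1\big)\int_{\cZ}\frac{\kappa_g}{\mathbf e(N\cZ)}\in\R(\al)[[q,w]].
\end{equation}

\begin{prp}\label{loc_prp}
There exist $w,Z_0,Z_1\in s\,\R[\al,q][[s]]$, homogeneous of degrees $2,0,0$, such that $Z_g=G_g(w)$ for $g=0,1$ and
$$w\big|_{\al=0}=\pm\frac{\partial\Om_0}{\partial s}\,,\qquad Z_0\big|_{\al=0}=\vt\Om_0,\qquad Z_1\big|_{\al=0}=\Om_1.$$
\end{prp}

The sums~\eqref{Gdfn_e} are expressed through one hypergeometric series. Define
\begin{equation}\label{Fdfn_e}
\Pi_d(z)=\prod_{j=0}^{d}\big(\al_1+(d-2j)z\big)\big(\al_2+(d-2j)z\big),\qquad
F(w)=\sum_{d=0}^{\infty}q^d\Res_{z=0}\frac{z\,\ee^{w/z}\,\nd z}{\Pi_d(z)}\,,
\end{equation}
$$A_0=F''-\frac{\be}{\be^2-q^2}\,,\qquad A_1=\vt F',\qquad A_2=\vt^2F,\qquad A_3=\vt^3\!\int_0^wF\,\nd w\,.$$
Here and in the next statement, $w$ is a variable independent of~$q$.

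\begin{prp}\label{sum_prp}
With $B=(q^2-\be^2)A_0^2+A_2^2-2A_1A_3+|\al|^2A_1^2$,
$$G_0=\pm\vt F,\qquad \vt G_1=\pm\frac18\big(B(w)-B(0)\big).$$
\end{prp}

\begin{proof}[{\bf\emph{Proof of Theorem~\ref{main_thm}}}]
Let $\cR\subset\R(\al)((q))$ be the ring of rational functions in $\al,q$ that are regular at $(\al,q)=(0,1)$. Write $F=\sum f_nw^n/n!$. Then $f_n=0$ if $n$ is odd or $n=0$, and $f_2=1/(\be-q)$. With $\Pi_{-1}=1$, we have
\begin{equation}\label{Pirec_e}
\Pi_d(z)=R(dz)\,\Pi_{d-2}(z)\qquad\forall\,d\ge1.
\end{equation}
Thus, $I=\sum_dq^d/\Pi_d(z)=\sum_nf_{n+2}z^n$ satisfies $R(z\vt)I=q^2I+\be+q$, and so
$$(q^2-\be^2)f_{n+2}=\vt^4f_{n-2}-|\al|^2\vt^2f_n\qquad\forall\,n\ge2.$$
It follows that $f_n\in\cR$ and
$$F\big|_{\al=0}=-\sum_{d\text{ odd}}a_d\,q^{-d}\frac{w^{2d}}{(2d)!}\,,\qquad\text{where}\quad a_d=\big((d-2)!!\big)^4.$$

Let $x=\partial_s\Om_0|_{q=1}$. Since one line passes through two points, $x=s+\ldots$. We evaluate the identity $Z_0=\pm(\vt F)(w)$ in $\cR[[s]]$ at $(\al,q)=(0,1)$ and obtain
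$$\frac{sx}{2}=\pm\frac{x}{2}\sum_{d\text{ odd}}a_d\frac{x^{2d-1}}{(2d-1)!}\,.$$
The leading terms show that the sign is plus. This proves~\eqref{g0_e}.

The coefficient of $s$ in the series $w$ of Proposition~\ref{loc_prp} is a unit in~$\cR$. Hence $G_1\in\cR[[w]]$, and $G_1$ is homogeneous of degree~0. At $\al=0$, this gives $\vt G_1=-\frac12w\,\partial_wG_1$. Let $G$ be the value of $G_1$ at $(\al,q)=(0,1)$ and
$$U_j(x)=\sum_{d\text{ odd}}d^ja_d\frac{x^{2d-2+j}}{(2d-2+j)!}\,,\qquad j=0,1,2,3.$$
By the two propositions, $G$ is even and $\Om_1|_{q=1}=G(x(s))$. For a suitable choice of the overall sign,
\begin{equation}\label{Gder_e}
4xG'(x)=1-U_0^2-U_2^2+2U_1U_3.
\end{equation}

It remains to simplify~\eqref{Gder_e}. For the rest of this proof, primes denote $\nd/\nd x$. Comparing coefficients, we find that
$$s'=U_0,\quad 2U_1=s+xU_0,\quad 2U_2=xU_1,\quad 2U_3'=xU_2',\quad 2U_0'=xU_3'-U_3.$$
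These relations imply that $sU_3+U_0^2-U_2^2$ has zero derivative, and so
\begin{equation}\label{firstint_e}
sU_3=1-U_0^2+U_2^2.
\end{equation}
Define $r=(1-x^4/16)U_0^2-1$ and $r_s=\nd r/\nd s$. The same relations give
$$U_3=\frac{x^2}{8}(s+3xU_0)-2\Big(1-\frac{x^4}{16}\Big)U_0'=\frac{x^2U_1}{4}-r_s\,.$$
Substituting this into~\eqref{firstint_e}, we obtain the second of the equations
\begin{equation}\label{ode_e}
(1+r)\Big(\frac{\nd x}{\nd s}\Big)^2=1-\frac{x^4}{16}\,,\qquad sr_s-r=\frac{s^2x^2}{16}\,;
\end{equation}
the first is the definition of~$r$. Since $r=O(s^4)$, it is the series in~\eqref{xdfn_e}. Finally,
$$4xG'=(s+2U_1)U_3-2U_2^2=\frac{sx^2}{8}(s+xU_0)-(2s+xU_0)r_s=xU_0r_s-2r-\frac{2rxU_0}{s}\,.$$
Dividing by $4xU_0$ gives~\eqref{g1_e}. Its right-hand side begins with $s^7/7!$, so the overall sign is the stated one.
\end{proof}

\section{Orientations and boundary strata}\label{strata_sec}

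\subsection{The orientations}\label{orient_subs}

All cohomology groups of real curves below denote their conjugation-invariant parts. For a real vector space~$E$, we orient $\R^4\otimes_\R E$ by the complex structure of $\R^4=\C^2$. This is compatible with exact sequences. If $E$ is complex, this orientation agrees with the one induced by the complex structure of~$E$. Indeed, the two are opposite on $\R^2\otimes_\R\C$, and $\R^4\otimes_\R E$ is a sum of an even number of such summands.

The \textsf{core} of a nodal genus~1 curve is its minimal subcurve of arithmetic genus~1. The \textsf{core} of a nodal genus~0 curve with marked points $p^+,\ov{p^+}$ is the minimal connected subcurve containing them. In both cases, the curve retracts onto its core.

A real stable map $f\colon C\lra\P^3$ consists of a real line bundle $\cL$ and an element of $\R^4\otimes H^0(\cL)$, up to isomorphism. We have $H^1(\cL)=0$ in genus~0, and also in genus~1 if $f$ is not constant on the core. In these cases, the moduli space is a smooth orbifold at~$f$, the nodes can be smoothed independently, and the determinant of the tangent space is
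\begin{equation}\label{det_e}
\det\big(\R^4\otimes H^0(\cL)\big)\otimes\lambda(C),\qquad
\lambda(C)=\frac{\det\Def(C)\otimes\det H^1(\cO_C)}{\det\aut(C)\otimes\det H^0(\cO_C)}\,.
\end{equation}
Here $\Def(C)$ and $\aut(C)$ are the spaces of real first-order deformations and automorphisms. The first factor in~\eqref{det_e} is oriented, and the second depends only on the curve.

If $C=\P^1$, we orient $\lambda(C)$ by fixing an orientation of $\mathfrak{sl}_2(\R)$; it is preserved by $PGL_2(\R)$. Suppose $C$ is an irreducible, at most nodal, curve of arithmetic genus~1 with a smooth real point. Then
$$H^1(\cO_C)\cong H^0(\omega_C)^*\cong\aut(C),$$
and so $\lambda(C)\cong\Def(C)$. This is the tangent line to the circle $\mathcal S$ of real Weierstrass cubics, the quotient of $\{(g_2,g_3)\in\R^2-0\}$ by scaling. We fix an orientation of~$\mathcal S$. The resulting orientation of $\fM_1(d)$ extends across the maps from irreducible nodal curves with a smooth real point. The admissible orientations extend as well, since $\omega_C$ is trivial for such curves.

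Let $\cT(d)$ be the space of elements of $\fM_0(d)$ with an orientation of $C(\R)$ and a point $p_0\in C(\R)$. Denote by $\ev_0\colon\cT(d)\lra L$ the evaluation at~$p_0$. We orient $\cM_0(d)$, $\cM_1(d)$, and $\cT(d)$ as fibrations over~$\fM_g(d)$.

Throughout, fibrations are oriented with the base first and boundaries with the outward normal last. Fiber integration is left-linear over forms on the base. Stokes' theorem then reads $\int\nd\omega=(-1)^{|\omega|}\int_\partial\omega$.

\subsection{The boundary strata}

Let $\cM(d)$ be one of $\cM_0(d),\cM_1(d),\cT(d)$. Denote by $\cM(d)^{(n)}$ the space of its elements with $n$ further points $p_1,\ldots,p_n\in C(\R)$, not necessarily distinct. We regard it as a compactly supported semialgebraic chain with rational coefficients. It lies in the $n$-th power of the coarse moduli space of complex stable maps with one extra marked point. Such chains have boundaries, push forward under continuous semialgebraic maps, and satisfy Stokes' theorem; see \cite[Section~3]{HLTV}.

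For $0<k<d$, the fiber product
\begin{equation}\label{tail_e}
\cM(d-k)^{(1)}\times_L\cT(k)
\end{equation}
parametrizes maps with a real rational \textsf{tail} of degree~$k$. We orient it as a fibration over $\cM(d-k)^{(1)}$ whose fibers are those of~$\ev_0$.

\begin{lmm}\label{bnd_lmm}
There is a sign $\epsilon$, independent of $d,k,n$ and of the choice of $\cM(d)$, such that for $n\ge1$ the boundary of $\cM(d)^{(n)}$ is the sum of
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item $\epsilon$ times the spaces of $n$-tuples of real points on the curves in~\eqref{tail_e}, for $0<k<d$;
\item if $\cM(d)=\cM_g(d)$, a chain of maps that are constant on the core.
\end{enumerate}
The terms in~(a) with an even number of points on the tail cancel. If $g=1$, the tuples $(f(\textnormal{core}),f(p_1),\ldots,f(p_n))$ arising in~(b) form a set of dimension at most $4d+n-2$.
\end{lmm}

\begin{proof}
Away from the maps in~(b), only one-nodal curves occur in codimension one. If the real locus of such a curve is just the node, the points $p_i$ cannot move and the stratum has codimension at least~2. The remaining irreducible nodal curves do not contribute, because all orientations extend across them. This leaves the curves with a tail.

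Let $C$ be the main component of such a curve, and $y$ a real coordinate near the node, positive on~$C(\R)$. Introduce the coordinate $\zeta=(y-a)/t$, with real parameters $(a,t)$. This gives a family with fibers $C$ for $t\neq0$, and $C\cup\P^1$ with the node $y=a$, $\zeta=\infty$ for $t=0$. Together with the deformations of~$C$, this family is versal. The infinitesimal isomorphisms between its fibers are spanned by $\aut(C)$ and by the two-dimensional algebra $\aff$ of affine changes of~$\zeta$. Thus, the line $\lambda$ of a fiber is
$$\lambda(C)\otimes(\det\aff)^*\otimes\det\R^2_{a,t}\,,$$
continuously in~$t$. For $t\neq0$, it is identified with $\lambda(C)$ by the action of~$\aff$, whose generators give $t\partial_a$ and~$t\partial_t$. The determinant $t^2$ is positive.

At $t=0$, the space $H^0(\cL)$ is an extension of $H^0(\cL|_C)$ by the space $\R^k$ of sections on the tail that vanish at the node. By~\eqref{det_e}, the orientation of $\cM(d)$ is therefore that of
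$$\cM(d-k)\times\big((\R^4\otimes\R^k)/\aff\big)\times\R^2_{a,t}\,.$$
The last two factors are even-dimensional, so their position is immaterial. The middle factor is the tangent space of the fiber of $\ev_0$ on~$\cT(k)$. Its two orientations differ by a sign independent of~$k$, since $\cT(k)$ is locally the quotient of $\R^4\oplus(\R^4\otimes\R^k)$ by scaling and affine maps.

If $t>0$, the orientation of $C(\R)$ is the one given by~$\zeta$. Replacing $\zeta$ by $-\zeta$ interchanges the two sides of $t=0$. These two sides thus correspond to the two orientations of the tail, and we obtain~(a). Reversing the orientation of a tail that carries $m$ of the points~$p_i$ multiplies the orientation by $(-1)^{m+1}$. This gives the cancellation.

For the last claim, suppose the maximal connected contracted subcurve containing the core meets the rest of the curve in $m$ points. The $m$ attached genus~0 maps and their common point vary in a space of dimension $4d+3-2m$. Since $f$ is a limit of maps from smooth curves, the derivatives of these maps at the attaching points are linearly dependent \cite[Theorem~1.2]{Zi}. This condition has codimension at least~3 if $m=1$ and at least~1 if $m=2$. The dimension is thus at most $4d-2$ for every~$m$, and the points $p_i$ add at most~$n$.
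\end{proof}

\begin{crl}\label{inv_crl}
The number $W_{g,d}$ is a signed count of the smooth real genus~$g$ degree~$d$ curves through any $2d$ generic points of~$L$.
\end{crl}

\begin{proof}
We push $\cT(d)^{(2d-1)}$ or $\cM_1(d)^{(2d)}$ forward to $L^{2d}$. On a boundary term of type~(a) that does not cancel, both components carry an odd number of the $2d$ points. One of them, of degree~$k$ say, then carries $m\ge2k+1$ points. Their images sweep out a set of dimension at most $4k+m\le3m-2$. Along with the last claim of Lemma~\ref{bnd_lmm}, this shows that the pushforward is a cycle. By Fubini's theorem, its degree is $\pm2W_{g,d}$. The maps through generic points are embeddings for dimensional reasons. Each of them is counted once for each admissible orientation, with the same sign.
\end{proof}

\section{Proof of Proposition~\ref{loc_prp}}\label{loc_sec}

\subsection{An evaluation map that ignores tails}

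Fix $N\in\Z^+$ and positive integers $\al_1,\al_2$; the latter determine a circle action. For $g=0,1$, let $\cC_g(d)$ be the set of isomorphism classes over~$\C$ of real stable genus~$g$ degree~$d$ maps with a real marked point~$p$. If $g=0$, these maps also carry the pair $p^+,\ov{p^+}$. The set $\cC_g(d)$ is a compact semialgebraic subset of the coarse moduli space. The \textsf{pointed core} of $(f,p)$ is obtained by restricting $f$ to the core, retracting $p$ to it, and stabilizing.

\begin{lmm}\label{tev_lmm}
There exist a unitary representation $V$ of the circle with a single nonzero weight and continuous equivariant semialgebraic maps
$$\tev\colon\cC_g(d)\lra V-0,\qquad 0\le d\le N,$$
such that $\tev(f,p)$ depends only on the pointed core. If $f$ is constant on the core, $\tev(f,p)$ depends only on this constant.
\end{lmm}

\begin{proof}
The formula $j[z_1,z_2]=(z_1^{2\al_2},z_2^{2\al_1})$ defines an equivariant map from $L=S^3/\pm$ to $V_0-0$, where $V_0=\C^2$ has the weight $2\al_1\al_2$. Let $J(f,p)=j(f(p))$. For $d=0$, we take $V=V_0$ and $\tev=J$.

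Suppose $\tev$ is defined in degrees below~$d$. Let $K\subset\cC_g(d)$ be the closed subset of maps whose cores have degree less than~$d$. The stated property prescribes $\tev$ on~$K$. To check continuity, consider a sequence in one stratum of~$K$ that converges to~$(f,p)$. After passing to a subsequence, its pointed cores converge to a stable map of degree less than~$d$ with the same pointed core as~$(f,p)$. The inductive hypothesis then applies.

On $K$, we have $\tev=\Phi J$, where $\Phi=\tev\,J^*/|J|^2$ is an invariant function with values in $\textnormal{Hom}(V_0,V)$. By the semialgebraic Tietze theorem \cite[Section~2.6]{BCR} applied to the orbit space, $\Phi$ extends to a continuous invariant semialgebraic function on~$\cC_g(d)$. We replace $V$ by $V\oplus V_0$ and set
$$\tev=\big(\Phi J,\ \textnormal{dist}(\cdot,K)\,J\big),$$
using an invariant semialgebraic metric. This map does not vanish.
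\end{proof}

\subsection{The bounding cochain}

Let $Y$ be either a point or $V-0$. In the first case, $\al_1,\al_2$ remain variables; in the second, we work modulo $q^{N+1}$. Let $\Ga$ be an invariant form on $L\times Y$ depending on $q$ and on other formal parameters, and vanishing when the latter do. We allow one odd parameter and require $\Ga$ to have odd total parity. Define
\begin{equation}\label{Zdfn_e}
Z_g(\Ga)=\sum_{d=1}^{\infty}q^d\!\int_{\cM_g(d)}\!\kappa_g\big(\ee^{\oint\Ga}-1\big),\qquad
\fm(\Ga)=-\epsilon\sum_{k=1}^{\infty}q^k(\ev_0\times\textnormal{id}_Y)_*\big(\ee^{\oint\Ga}-1\big).
\end{equation}
In the first formula, $\Ga$ is pulled back by $(f(p),\tev(f,p))$. In the second, we work over $\cT(k)\times Y$, and the $Y$-coordinate is constant along the curve. The $n$-th term of each exponential is understood as an integral over the chain with $n$ real points. Since $SO(4)$ acts transitively on~$L$, the map $\ev_0$ is a locally trivial fibration. Hence $\fm(\Ga)$ is a smooth even form on $L\times Y$.

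\begin{lmm}\label{stokes_lmm}
For $g=0,1$ and $\Ga$ as above,
\begin{equation}\label{stokes_e}
\sum_{d=1}^{\infty}q^d\!\int_{\cM_g(d)}\!\kappa_g\,\ee^{\oint\Ga}\oint\big(\nd_\al\Ga+\fm(\Ga)\big)=0.
\end{equation}
If $Y$ is a point, then
\begin{equation}\label{bianchi_e}
\nd_\al\fm(\Ga)=\pm\sum_{k=1}^{\infty}q^k\,\ev_{0*}\Big(\ee^{\oint\Ga}\oint\big(\nd_\al\Ga+\fm(\Ga)\big)\Big).
\end{equation}
\end{lmm}

\begin{proof}
We apply Stokes' theorem to $\kappa_g(\ee^{\oint\Ga}-1)$, term by term. The interior integral is the part of~\eqref{stokes_e} involving $\nd_\al\Ga$. On the stratum~\eqref{tail_e}, $\ee^{\oint\Ga}$ is the product of the corresponding forms for the two components. By Lemma~\ref{tev_lmm}, the value of $\tev$ at a point of the tail is its value for the main component at the node. Integrating over the tail, and then over the position of the node, thus gives the part of~\eqref{stokes_e} involving $\fm(\Ga)$.

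The chain in Lemma~\ref{bnd_lmm}(b) does not contribute. If $g=0$, it is mapped into~$L$ by the evaluation at~$p^+$, and so $\kappa_0$ vanishes on~it. If $g=1$, the integrand is pulled back from a set of dimension at most $4d+n-2$, while the chain has dimension $4d+n-1$.

The same argument applies to~$\cT(d)$, with $\kappa_g$ replaced by the pullback under $\ev_0$ of an arbitrary invariant form on~$L$. This gives~\eqref{bianchi_e}.
\end{proof}

\begin{lmm}\label{mc_lmm}
There exist $\ga\in s\,\Om^*(L)^{\bT}[\al,q][[s]]$ and $u\in s\,\R[\al,q][[s]]$, homogeneous of degrees 1 and~2, such that
\begin{equation}\label{mc_e}
\nd_\al\ga+\fm(\ga)=u,\qquad \ga\big|_{\al=0}=s\nu,\qquad u\big|_{\al=0}=\pm2\frac{\partial\Om_0}{\partial s}\,.
\end{equation}
\end{lmm}

\begin{proof}
Since $H^2(L;\R)=0$, we can choose invariant primitives of the closed invariant 2-forms on~$L$ in a linear way. Adding a primitive of $\iota_\xi\nu$ to $\nu$ gives a form $\nu_\al$ for which $\nd_\al\nu_\al$ is a closed function, hence a constant. The form $s\nu_\al$ solves the first two equations modulo~$q$.

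Suppose $\ga$ solves them modulo~$q^k$. Let $\omega$ be the coefficient of $q^k$ in $\nd_\al\ga+\fm(\ga)$; we assume that $\ga$ has no terms of order $q^k$ or higher. Since $\oint1=0$, \eqref{bianchi_e} gives $\nd_\al\omega=0$. The 2-form part of~$\omega$ is thus closed; let $\ga_k$ be its primitive. Then $\omega-\nd_\al\ga_k$ is a constant, and $\ga-q^k\ga_k$ solves the first equation modulo~$q^{k+1}$. At $\al=0$, $\omega$ is a coefficient of the $SO(4)$-invariant even form $\fm(s\nu)$ and is therefore constant. Hence $\ga_k|_{\al=0}=0$.

The fibers of $\ev_0$ on $\cT(k)$ have dimension $4k-2$, so the construction is homogeneous. In particular, the coefficient of each power of~$s$ is polynomial in~$q$. Finally,
$$u\big|_{\al=0}=\int_L\nu\,\fm(s\nu)=-\epsilon\sum_{k=1}^{\infty}2W_{0,k}\,q^k\frac{s^{2k-1}}{(2k-1)!}\,.\qedhere$$
\end{proof}

We set $w=-u/2$ and $Z_g=Z_g(\ga)$. These series have the degrees stated in Proposition~\ref{loc_prp}. They also have the stated values at $\al=0$, by \eqref{Wdfn_e}, \eqref{mc_e}, and the equality $\int_Cf^*H=d$. It remains to show that $Z_g=G_g(w)$.

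\subsection{The localization step}

The coefficients of $Z_g$ and $G_g(w)$ are rational functions of~$\al$. It is thus enough to compare them modulo $q^{N+1}$ for all positive integers $\al_1,\al_2$ outside a finite set of ratios. We may then assume that the circle and the torus have the same fixed maps in degrees up to~$N$.

Wherever $\xi\neq0$, the 1-form $\theta$ dual to $\xi$ in an invariant metric gives an odd form $\theta/\nd_\al\theta$ whose equivariant differential is~1. Let $\eta$ and $\eta_L$ be these forms on $V-0$ and on~$L$.

\begin{lmm}\label{gauge_lmm}
With $\ga$ and $u$ as in Lemma~\ref{mc_lmm}, $Z_g(\ga)=Z_g(u\eta)$ modulo $q^{N+1}$.
\end{lmm}

\begin{proof}
Let $u_0$ be a new even parameter and $\ve$ an odd one. On $L\times(V-0)$, define
$$\Ga_s=\ga+(u_0-u)\eta,\qquad \Ga=\Ga_s+\ve\,\eta\,\partial_s\ga.$$
In the definition of~$\fm$, the form $\eta$ has no component along the curve. Thus,
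$$\fm(\Ga)=\fm(\ga)+\ve\,\eta\,\partial_s\fm(\ga).$$
By~\eqref{mc_e} and $\nd_\al\eta=1$,
$$\nd_\al\Ga+\fm(\Ga)=u_0-\ve\,\partial_s\ga+\ve\,\eta\,\partial_su=u_0-\ve\,\partial_s\Ga_s\,.$$
Since $\oint u_0=0$ and $\ve^2=0$, \eqref{stokes_e} states that $\partial_sZ_g(\Ga_s)=0$. Hence $Z_g(\Ga_s)=Z_g(u_0\eta)$. The claim follows by substituting $u_0=u$.
\end{proof}

We now evaluate the integrals of $\kappa_g(\oint\eta)^n$, with $n\ge1$, that make up $Z_g(u\eta)$. Let $P$ be a product of projective spaces with a circle action. We choose it so that it contains the coarse moduli space equivariantly and $\kappa_g$ is the restriction of a closed form on~$P$. The pushforward of $\cM_g(d)^{(n)}$ to $P\times(V-0)^n$ is a cycle. Indeed, by Lemma~\ref{tev_lmm}, this map forgets the position of at least one point~$p_i$ on each boundary term of Lemma~\ref{bnd_lmm} that does not cancel.

We can therefore multiply the integrand by an equivariantly closed form on~$P$ that is cohomologous to~1 and supported arbitrarily close to the fixed locus. Over its support, the compactified moduli space is an oriented orbifold without boundary, and the real loci of the curves form a smooth bundle. Since $\eta_L-\eta=\nd_\al(\eta\,\eta_L)$, we can also replace $\eta$ by~$\eta_L$ there. The integrand is now smooth, and the localization theorem of~\cite{AB} applies.

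On a fixed map, $\xi$ rotates the real circle of a degree~$d'$ cover of $P_hP_{-h}$ at the rate of $2h/d'$ turns per unit time. The 1-form part of $\eta_L$ takes the value $-1$ on~$\xi$. Thus, $\oint u\eta_L$ restricts on~$\cZ$ to the constant $-u\mu(\cZ)/2=w\mu(\cZ)$. This gives $Z_g(u\eta)=G_g(w)$ and completes the proof of Proposition~\ref{loc_prp}.

\section{Proof of Proposition~\ref{sum_prp}}\label{sum_sec}

\subsection{The fixed loci}

The conjugation of a fixed map preserves no node and no contracted component. Its fixed points on the dual graph are therefore isolated and correspond to covers of the lines $P_hP_{-h}$. There is one such cover in genus~0. In genus~1 there are two, both on the loop, and at least one has real points. The domain is thus
$$C_1\cup\Sigma\cup\ov\Sigma\qquad\text{or}\qquad C_1\cup\Sigma\cup\ov\Sigma\cup C_2,$$
where $C_1,C_2$ are the real components and $\Sigma$ is a two-pointed complex genus~0 stable map of some degree~$k$. In the first case $\Sigma$ joins $C_1$ to~$p^+$; in the second it joins $C_1$ to~$C_2$. If $k=0$, then $\Sigma$ is a point.

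Let $\cN(d)$ be the space of real degree~$d$ maps from smooth genus~0 curves, with or without real points, with a non-real marked point. It is locally the quotient of $\R^4\otimes H^0(\cL)$ by scaling and by rotation about the marked point. We orient it accordingly. The fixed loci lie in the strata parametrized by
\begin{equation}\label{strata_e}
\cN(d_1)\times_{\P^3}\ov M_{0,2}(\P^3,k)\qquad\text{and}\qquad
\cN(d_1)\times_{\P^3}\ov M_{0,2}(\P^3,k)\times_{\P^3}\cN(d_2),
\end{equation}
where $\ov M_{0,2}(\P^3,0)$ means~$\P^3$. The normal bundles of these strata are complex. This determines a \textsf{product orientation} of the moduli space near them. The sign change in the next lemma is the analogue of those in \cite{Wal,Teh,GZ3}.

\begin{lmm}\label{sign_lmm}
The orientation of Section~\ref{orient_subs} and the product orientation differ by a sign independent of the map and of $d_1,d_2,k$. In genus~1, the sign when both $C_1$ and $C_2$ have real points is opposite to the sign when only one does.
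\end{lmm}

\begin{proof}
We have $\P^3=(\R^4\otimes\C-0)/\C^*$, and the two orientations of $\R^4\otimes E$ agree for complex~$E$. Thus, both orientations use the same orientation of the first factor in~\eqref{det_e}, and the sign depends only on the curve. By density, we can assume that $\Sigma$ is $\P^1$ or a point. In the first case, the automorphisms $\C^*$ of $\Sigma$ cancel the smoothing parameter of the node $C_1\cap\Sigma$ complex-linearly. Smoothing this node reduces the comparison to the second case. This settles genus~0.

In genus~1, we are left with the smoothing parameter $t\in\C$ of the conjugate nodes, the rotations of $C_1$ and~$C_2$, and $H^1(\cO_C)$. The sum of the rotations cancels the argument of~$t$, and their difference cancels $H^1(\cO_C)$. These identifications are the same for the two real structures $y\mapsto\pm1/\bar y$ on each~$C_i$, since the real differential is $\mathfrak i\,\nd y/y$ in both cases. Up to a universal sign, the product orientation thus corresponds to $\nd|t|$. This covector points away from the cubic in $\mathcal S$ with an isolated real node. The smoothed curve has two real circles if both components have real points, and one otherwise. These two kinds of curves lie on opposite sides of the nodal cubic in~$\mathcal S$.
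\end{proof}

For each $h$, the space $\cN(d)$ has a fixed point that sends the marked point to~$P_h$ and whose domain has real points. If $d$ is even, it has a second such fixed point whose domain has no real points. Both have the automorphism group~$\Z_d$. Set $z=h/d$; the tangent weight of the domain at the marked point is~$2z$.

The weights of $\R^4\otimes H^0(\cL)$ at either fixed point are the factors $\al_i+mz$ of $\Pi_d(z)$. Exactly one of them vanishes, and it has $m=\pm d$. The corresponding complex line is the tangent space to the orbit of scaling and rotation. The orientation of the orbit differs from the complex one by the sign of~$m$, up to a universal sign. Up to the same sign, the contribution of either fixed point, including the factor $1/d$ for automorphisms, is therefore
\begin{equation}\label{edge_e}
c(h,d)=\Res_{z=h/d}\frac{\nd z}{\Pi_d(z)}\,.
\end{equation}

\subsection{The sums over the fixed loci}

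Let $\phi_h=R(H)/(H-h)$ be the class of~$P_h$ and $Q=q^2$. Define
\begin{align*}
S_j(h,\hbar)&=h^j+\sum_{k=1}^{\infty}Q^k\!\int_{\ov M_{0,2}(\P^3,k)}\frac{\ev_1^*\phi_h\;\ev_2^*H^j}{\hbar-\psi_1}\,,\\
S(h_1,\hbar_1;h_2,\hbar_2)&=\frac{\delta_{h_1h_2}R'(h_1)}{\hbar_1+\hbar_2}+\sum_{k=1}^{\infty}Q^k\!\int_{\ov M_{0,2}(\P^3,k)}\frac{\ev_1^*\phi_{h_1}\;\ev_2^*\phi_{h_2}}{(\hbar_1-\psi_1)(\hbar_2-\psi_2)}\,.
\end{align*}
We abbreviate $S_i(h_1,\hbar_1)S_j(h_2,\hbar_2)$ as $S_iS_j$. By Givental's formulas for projective space \cite[Sections~6,\,9]{Gi} (see also~\cite{GT}),
\begin{gather}
\label{Sj_e}
S_j(h,\hbar)=\sum_{k=0}^{\infty}Q^k\frac{(h+k\hbar)^j}{\prod_{m=1}^kR(h+m\hbar)}\qquad\forall\,j\le3,\\
\label{S_e}
(\hbar_1+\hbar_2)S=\sum_{i+j=3}S_iS_j-|\al|^2\big(S_0S_1+S_1S_0\big).
\end{gather}

The right-hand side of~\eqref{S_e} is a double series with numerators $\Delta=(R(a)-R(b))/(a-b)$, where $a=h_1+k_1\hbar_1$ and $b=h_2+k_2\hbar_2$. In such a series, either of the numerators $R(a)$ and $R(b)$ can be replaced by~$Q$. In particular, the numerators $(a-b)\Delta$ give zero. Modulo $a-b$, we have $a\hbar_2+b\hbar_1\equiv(\hbar_1+\hbar_2)(a+b)/2$. Furthermore,
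$$\frac{a+b}{2}\,\Delta=\frac{R(a)+R(b)}{2}-\be^2+a^3b+a^2b^2+ab^3-|\al|^2ab.$$
We thus obtain the following identity, whose coefficients are rational functions of $\hbar_1,\hbar_2$:
\begin{equation}\label{Sder_e}
\Big(Q\frac{\partial}{\partial Q}+\frac{h_1}{\hbar_1}+\frac{h_2}{\hbar_2}\Big)S
=\frac{(Q-\be^2)S_0S_0+S_3S_1+S_2S_2+S_1S_3-|\al|^2S_1S_1}{\hbar_1\hbar_2}\,.
\end{equation}
Both sides are regular at $\hbar_i=2h_i/d_i$.

The nonzero poles of $1/\Pi_D$ are the points $h/d$ with $D-d\in2\Z^{\ge0}$. By \eqref{Pirec_e}, \eqref{edge_e}, and~\eqref{Sj_e}, every function $\chi$ holomorphic on~$\C^*$ therefore satisfies
\begin{equation}\label{res_e}
\sum_{h,d}q^dc(h,d)\,S_j\Big(h,\frac{2h}{d}\Big)\,\chi\Big(\frac hd\Big)
=\sum_{D=1}^{\infty}q^DD^j\sum_{z\neq0}\Res\frac{z^j\chi(z)\,\nd z}{\Pi_D(z)}\,.
\end{equation}
The same holds with both $d$ and $D$ restricted to even values. In the cases below, there is no residue at infinity because $\deg\Pi_D\ge4$. The inner sum is then minus the residue at~0.

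In genus~0, the sum over the fixed maps $\Sigma$ gives $S_1(h,2h/d)$. Thus, $\pm G_0$ is the sum~\eqref{res_e} with $j=1$ and $\chi=\ee^{w/z}-1$. It equals $-\vt F$.

In genus~1, each fixed map arises from~\eqref{strata_e} in four ways, according to the choices of $C_1$ and~$\Sigma$. Let $z_i=h_i/d_i$. If there are two real circles, they bound an annulus after smoothing. An admissible orientation agrees with the boundary orientation on exactly one of them, and so $\mu(\cZ)=\pm(1/z_1-1/z_2)$. Let $\delta_d$ be~1 if $d$ is even and 0 otherwise, and define
$$\Psi(w)=\frac14\sum_{h_1,d_1,h_2,d_2}q^{d_1+d_2}c(h_1,d_1)\,c(h_2,d_2)\,S(h_1,2z_1;h_2,2z_2)
\big(\ee^{w/z_1}-\delta_{d_1}\big)\big(\ee^{-w/z_2}-\delta_{d_2}\big).$$
By Lemma~\ref{sign_lmm} and~\eqref{edge_e}, $\pm G_1$ is the even part in~$w$ of $\Psi(w)-\Psi(0)$.

On the summands of~$\Psi$, the operator $\vt$ acts as twice the operator in~\eqref{Sder_e}. Hence $\vt\Psi$ is a sum of products of series~\eqref{res_e} with $\chi=(\ee^{\pm w/z}-\delta_d)/z$. For $j=1,2,3$, this series is $-A_j(\pm w)$ by~\eqref{Fdfn_e}. For $j=0$, it is
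$$-\Big(F''(\pm w)-\frac1\be\Big)+\sum_{D\ge2\text{ even}}\frac{q^D}{\be^{D+1}}=-A_0(\pm w).$$
Since $A_0,A_2$ are even and $A_1,A_3$ are odd, we conclude that $\vt\Psi=B/8$. This completes the proof of Proposition~\ref{sum_prp}.

\section{Positivity and growth}\label{appl_sec}

We now prove Theorem~\ref{growth_thm}. Let $\zeta^4=-1$ and define
$$y(\si)=\zeta^{-1}x(\zeta\si),\qquad \rho(\si)=-r(\zeta\si),\qquad \Phi(\si)=\Om_1\big|_{q=1,\,s=\zeta\si}\,,\qquad \cD=\si\frac{\nd}{\nd\si}\,.$$
The series $y/\si$ and $\rho$ involve only powers of~$\si^4$. By \eqref{ode_e} and~\eqref{g1_e},
\begin{equation}\label{rot_e}
(1-\rho)\,y'^2=1+\frac{y^4}{16}\,,\qquad \cD\rho-\rho=\frac{\si^2y^2}{16}\,,\qquad
\cD\Phi=\rho-\frac{\cD\rho}{4}+\frac{\rho\,\theta}{2}\,,
\end{equation}
where $\theta=\cD\log(y/\si)$. Thus, $\Phi$ is a series in~$\si^4$, and so $W_{1,d}=0$ for odd~$d$. A subscript $n$ on a power series will denote its $n$-th coefficient. For even~$d$, we have $(-1)^{d/2}W_{1,d}=(2d)!\,\Phi_{2d}$.

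\subsection{The lower bound}

Let $v(\si)=\int_0^\si(1-\rho)^{-1/2}\nd\si$. Then $y=Y(v)$, where $Y(v)=v+\ldots$ solves
$$Y'^2=1+Y^4/16,\qquad Y''=Y^3/8.$$
The coefficients of $Y$ are nonnegative. By induction on the order and the second equation in~\eqref{rot_e}, so are those of $\rho$, $v$, and~$y$.

\begin{lmm}\label{theta_lmm}
For all $k\in\Z^+$, $\theta_{4k}\ge2\cdot48^{-k}/(4k+1)$.
\end{lmm}

\begin{proof}
The function $Y'/Y$ satisfies $(Y'/Y)''=2(Y'/Y)^3$. Writing it as $(1+b(v))/v$, we obtain
$$(n-4)(n+1)b_n=\big(6b^2+2b^3\big)_n\,.$$
Since $b$ is a series in $v^4$ beginning with $v^4/40$, its coefficients are nonnegative. The same is then true of $\log(Y/v)$. Hence $\theta_n\ge\varphi_n$, where $\varphi=\cD\log(v/\si)$.

With $P=\cD\rho/(2(1-\rho))$, we have
$$\cD\varphi+\varphi=P+\varphi(P-\varphi),\qquad \cD P=\frac{\cD^2\rho}{2(1-\rho)}+2P^2.$$
The second equation gives $(P^2)_n\le nP_n$. If $0\le\varphi_j\le P_j$ for all $j<n$, the first then gives
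$$P_n\le(n+1)\varphi_n\le P_n+(P^2)_n\le(n+1)P_n.$$
By induction, $\varphi_n\ge P_n/(n+1)$ for all~$n$. Finally, $\rho_4=1/48$ implies that $P_{4k}\ge2\cdot48^{-k}$.
\end{proof}

Let $T=\si^2y^2/16$. Then $\rho_n=T_n/(n-1)$ and $\cD T-4T=2\theta T$. The last equation in~\eqref{rot_e} becomes
\begin{equation}\label{pos_e}
n\Phi_n=\frac12\sum_{4\le m\le n-4}T_m\,\theta_{n-m}\bigg(\frac1{m-1}-\frac1{n-1}\bigg).
\end{equation}
For $n=4$, the sum is empty and so $W_{1,2}=0$. All terms in~\eqref{pos_e} are nonnegative. For $n=2d$ with $d\ge4$ even, we keep only the term $m=4$. Since $T_4=1/16$, Lemma~\ref{theta_lmm} gives
$$(2d)!\,\Phi_{2d}\ge\frac{2d-4}{2d-3}\cdot\frac{(2d-2)!}{48^{d/2}}\,.$$
Along with Corollary~\ref{inv_crl}, this proves~\eqref{bound_e}.

Let $\textnormal{GW}_{g,d}$ be the complex genus~$g$ degree~$d$ invariant of~$\P^3$ with $2d$ point insertions. By \cite[Section~6]{Ge},
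$$E_{1,d}=\textnormal{GW}_{1,d}+\frac{2d-1}{12}\,\textnormal{GW}_{0,d}\,.$$
The genus~$g$ potential of $\P^3$ has a positive radius of convergence~\cite{CI}. Therefore, $E_{1,d}\le C^d(2d)!$ for some $C\in\R^+$. Combining this with~\eqref{bound_e}, we obtain~\eqref{logeq_e}.

\subsection{The asymptotics}

The function $Y$ increases to infinity on a finite interval $[0,v_\infty)$, and $\int_0^{v_\infty}Y^2\nd v=\infty$. By Pringsheim's theorem, the series $Y$ and $\log(Y/v)$ converge for $|v|<v_\infty$. We view $\si$ as a function of~$v$ and denote $\nd/\nd v$ by a dot. By~\eqref{rot_e},
$$\dot\si^2=1-\rho,\qquad 2\si\ddot\si=-\rho-\frac{\si^2Y^2}{16}\,,\qquad 16\,\dddot\si+Y^2\dot\si+Y\dot Y\si=0.$$
The last equation is linear, and so $\si$ and $\rho$ are holomorphic for $|v|<v_\infty$. On the positive axis, $\rho\ge0$ and $\ddot\si\le-\si Y^2/32$ as long as $\dot\si>0$. Thus, $\dot\si$ has a first zero $v_0\in(0,v_\infty)$, and $\ddot\si(v_0)<0$. Let $\si_0=\si(v_0)$.

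The series $v(\si)$ and $\rho(\si)$ have nonnegative coefficients and continue analytically along $[0,\si_0)$. They therefore converge for $|\si|\le\si_0$, with $|v|\le v_0$ and $|\rho|\le1$. Since $\rho_4>0$, we have $\rho=1$ on this disk only if $\si^4=\si_0^4$. At every other point of the disk, $\dot\si\neq0$ and so $v(\si)$ extends analytically. At $\si_0$, it has a square-root branch point.

By~\eqref{rot_e},
$$\dot\Phi=\frac{\rho\,\dot Y}{2Y}-\frac{\dot\si\ddot\si}{2}-\frac{Y^2\si\dot\si}{32}\,.$$
Hence $\Phi$ is a holomorphic function of $v$ for $|v|<v_\infty$, and $\dot\Phi(v_0)=\dot Y(v_0)/(2Y(v_0))>0$. As a function of~$\si^4$, the series $\Phi$ thus has a single singularity on its circle of convergence. Near it, $\Phi$ is a convergent series in $(\si_0^4-\si^4)^{1/2}$ with a negative linear coefficient. Darboux's theorem now gives~\eqref{asymp_e} and completes the proof of Theorem~\ref{growth_thm}.

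\end{document}
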